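\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\dlog}{d\log}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

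\begin{document}

\title[Formal Desingularizations of Singly Exponential Size]{Formal Desingularizations of Singly Exponential Size\\ -- The Jung Method in Arbitrary Dimension --}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a projective variety of dimension $n$ and degree $d$ over a field of characteristic zero, not necessarily algebraically closed, has a formal desingularization consisting of $d^{n^{O(1)}}$ formal prime divisors. The underlying desingularization is projective and an isomorphism outside the discriminant, and the same bound holds for its whole dual complex. Examples show that the exponent must grow at least linearly in $n$. The proof combines the method of Jung with the minimal model program for a flag of projections and an estimate obtained in positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

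Hironaka's theorem \cite{Hir} provides every variety in characteristic zero with a desingularization, but it says little about the size of the result. Beck \cite{Beck} observed that many computations need only the completed local rings along the exceptional divisors. He called such a list a \emph{formal desingularization} and constructed one for surfaces in $\P^3$ by the method of Jung \cite{Jung}: project onto a plane, make the discriminant normal crossing, normalize, and resolve the remaining toroidal singularities.

How long must the list be in higher dimensions? Curves can be resolved in polynomial time \cite{Kozen}. In general, Bierstone, Grigoriev, Milman and W{\l}odarczyk \cite{BGMW1,BGMW2} bound the output of Hironaka's algorithm for a subvariety of $\P^n$ by a function in the Grzegorczyk class $\mathcal{E}^{n+3}$. Bogomolov--Pantev \cite{BP} and Abramovich--de Jong \cite{AdJ} use projections in all dimensions. However, each projection may square the degree of the discriminant, so their constructions pass through objects of doubly exponential degree. For local parametrizations, as opposed to a global model, Binyamini and Novikov \cite{BN} obtained bounds that are polynomial in the degree in each fixed dimension.

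The aim of this paper is a \emph{singly exponential} bound for a global desingularization. In Section~\ref{sec.Concept} we state the result and show that exponential growth cannot be avoided. In Section~\ref{sec.Theory} we start from a tower of projections of uncontrolled size and contract what is superfluous, one projection at a time. The resulting model is still locally toric. In Section~\ref{sec.Count} we bound its size and resolve its singularities. Section~\ref{sec.Conclusion} says what remains open, and an appendix collects the results that we quote.

Several ideas are borrowed. The passage between relative minimal models and foliations is due to Ambro, Cascini, Shokurov and Spicer \cite{ACSS}. The link between log canonicity and non-nilpotent vector fields comes from McQuillan--Panazzolo \cite{MP}, and Lemma~\ref{lem.Charts} is a statement of logarithmic Lipman--Zariski type, compare \cite{Berg}. Our radii are instances of the norms on forms in \cite{Tem}. We use Frobenius traces in the spirit of \cite{MS,Pat} and convex bodies as in \cite{KK}. The final toric step uses the valuations of Ito--Reid \cite{IR}; related subdivisions appear in \cite{BvT}.

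We fix some notation. Throughout, $\E$ is a field of characteristic zero with algebraic closure $k$, and $n,d\ge2$. A number is \emph{small} if its absolute value is at most $d^{n^c}$ for an absolute constant $c$, which may change from one statement to the next. Thus a small number raised to a power $n^{O(1)}$ is small. The \emph{degree} of a rational function on $\P^n$ is the common degree of its numerator and denominator. A \emph{valuation} is a real Abhyankar valuation that is trivial on the ground field. For a valuation $\nu$ of a field $K$ we write $\wt h\in\gr_\nu K$ for the initial form of $h$ and $\wt K$ for the fraction field of $\gr_\nu K$.

\section{Formal Desingularizations}\label{sec.Concept}

Let $X$ be an integral projective $\E$-scheme. A \emph{formal prime divisor} is the natural morphism to $X$ from the spectrum of a completed divisorial valuation ring of $\E(X)$. Its \emph{center} is the image of the closed point.

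\begin{dfn}[Formal Desingularization, after \cite{Beck}]
Let $\mathcal{S}$ be a finite set of formal prime divisors and $Z$ the closure of their centers. Then $\mathcal{S}$ is a \emph{formal desingularization} if there is a proper birational morphism $X'\to X$, with $X'$ regular, that is an isomorphism outside $Z$ and for which the preimage of $Z$ is a divisor whose components yield exactly the members of $\mathcal{S}$.
\end{dfn}

The \emph{strata} of a divisor are the connected components of the sets of points lying on exactly a prescribed collection of its components. We always count them over $k$.

\begin{thm}[Size of Jung Desingularizations]\label{thm.Main}
There is an absolute constant $c$ with the following property. Let $X\to\P^n_\E$ be a finite surjective morphism of degree at most $d$ that is \'etale outside a hypersurface $D_0$ of degree at most $d$. Then there is a projective birational morphism $X'\to X$ over $\E$ such that
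\begin{enumerate}
\item $X'$ is smooth and $X'\to X$ is an isomorphism above $\P^n\setminus D_0$,
\item the pullback of $D_0$ has simple normal crossing support, and
\item its number of strata and its multiplicities are at most $d^{n^c}$.
\end{enumerate}
\end{thm}

The case $X=\P^n$ is a log resolution of the hypersurface $D_0$.

\begin{cor}[Size of Formal Desingularizations]
Every integral projective $\E$-scheme of dimension $n$ and degree $d$ has a formal desingularization with $d^{n^{O(1)}}$ members.
\end{cor}
\begin{proof}
Project it finitely and birationally onto a hypersurface of $\P^{n+1}$, and then onto $\P^n$. The composite is \'etale outside the discriminant of the hypersurface, which has degree $d(d-1)$. Apply the theorem and complete the local rings of $X'$ along the components above the discriminant.
\end{proof}

\begin{ex}[A Lower Bound]\label{ex.Lower}
Let $p$ be a polynomial of degree $l$ with $l$ distinct rational roots. The hypersurface $\sum_{i=0}^n p(x_i)^{n+1}=0$ has degree $d=(n+1)l$. It has $l^{n+1}$ singular points whose tangent cones are cones over smooth hypersurfaces with trivial canonical class. The divisors obtained by blowing up these points are not ruled, so they appear on every desingularization \cite{Abh}. Hence every formal desingularization has at least $(d/(n+1))^{n+1}$ members.
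\end{ex}

\section{The Method of Jung for a Flag of Projections}\label{sec.Theory}

Unless stated otherwise we now work over $k$. Let $D$ be the sum of $D_0$ and the $n+1$ coordinate hyperplanes, and let $H$ be the hyperplane at infinity. We use the same letters for their pullbacks. Then
\[
U:=\P^n\setminus D=\spec A,\qquad A=k[x_1,\dots,x_n][1/f],\qquad \deg f\le d+n .
\]
Put $K_m:=k(x_{m+1},\dots,x_n)$ and $K:=K_0$. Let $\FF_m$ be the space of derivations spanned by $\partial_1,\dots,\partial_m$, that is, of those which kill $K_m$.

\subsection{The Radii of a Valuation}

For a derivation $\xi$ put $\nu(\xi):=\inf_h\nu(\xi h/h)$. The derivations with $\nu(\xi)\ge0$ form a free module $\Theta_\nu$ of rank $n$ over the valuation ring, and each of them induces a derivation $\wt\xi$ of $\wt K$ of degree zero (Lemma~\ref{lem.Lattice}). Choose a basis $\xi_1,\dots,\xi_n$ of $\Theta_\nu$ with $\xi_i\in\FF_i$. For nonzero functions $g=(g_1,\dots,g_m)$ set
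\[
J_m(g):=\det(\partial_ig_j/g_j)_{i,j\le m},\qquad \rho_m(\nu):=-\min_g\nu(J_m(g)).
\]
We call $g$ \emph{adapted} to $\nu$ if it attains this minimum. We have
\begin{equation}\label{eqn.Jac}
\det(\xi_ig_j/g_j)_{i,j\le m}=J_m(g)\prod_{i\le m}\xi_ix_i .
\end{equation}
Hence $g$ is adapted if and only if $\det(\wt\xi_i\wt g_j)\ne0$, and
\[
\rho_m(\nu)=e_1(\nu)+\dots+e_m(\nu),\qquad\text{where } e_i(\nu):=\nu(\xi_ix_i).
\]
We call the $e_i(\nu)$ the \emph{radii} of $\nu$. They do not change when $\nu$ is extended to a finite extension of $K$. An adapted $n$-tuple contains an adapted $m$-tuple for every $m$.

\begin{ex}
If $n=2$ and $\nu$ is monomial in $x_1-c(x_2)$ and $x_2$, then the radii are the values of these two functions.
\end{ex}

\subsection{Contracting the Tower}

\begin{thm}[The Flag Model]\label{thm.Model}
There is a projective birational morphism $Y\to\P^n$ from a normal variety, defined over $\E$ and an isomorphism outside $D_0$, with the following properties. Let $B$ be the reduced preimage of $D$ and put $P_m:=\sum_{E\subseteq B}\rho_m(\ord_E)E$. Then for $1\le m\le n$:
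\begin{enumerate}
\item $P_m$ is $\Q$-Cartier, and $\rho_m(\nu)\ge\nu(P_m)$ for all divisorial valuations $\nu$.
\item There is a nef $\Q$-divisor $L_m$ such that $L_m-P_m$ is a non-negative combination of $H,P_1,\dots,P_{m-1}$.
\end{enumerate}
Moreover $L_n$ is ample.
\end{thm}
\begin{proof}
\emph{The tower.} There are smooth projective models $Z_m$ of $K_m$, with simple normal crossing boundaries $\Sigma_m$, and log smooth morphisms $Z_0\to Z_1\to\dots\to Z_n$, such that $Z_0$ dominates a given model and $\Sigma_0$ contains the preimage of a given proper closed subset. Indeed, apply Theorem~\ref{thm.AK} to $K/K_1$, and apply induction to the resulting base and its boundary. Then pull back in the category of fine saturated log schemes and resolve toroidally. We take $\P^n$ and $D$ as the given data.

Write $\varphi_m$ for the map to $Z_m$. Let $\Delta_m$ be the reduced support of $D+\varphi_m^*\Sigma_m$, so that $\Sigma_0\ge\Delta_1\ge\dots\ge\Delta_n$. Use $dx_{m+1}\wedge\dots\wedge dx_n$ to define the canonical divisor $K_{Z_m}$. The relative log canonical bundle of $\varphi_j$ is locally generated by a form
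\[
\dlog g_1\wedge\dots\wedge\dlog g_j=J_j(g)\,dx_1\wedge\dots\wedge dx_j.
\]
Thus $\rho_j(\nu)\ge\nu\bigl(K_{Z_0}+\Sigma_0-\varphi_j^*(K_{Z_j}+\Sigma_j)\bigr)$. For a prime divisor $E\subset Z_0$ and $\nu=\ord_E$ this is an equality if $E\subseteq\Sigma_0$ or $E$ is vertical over $Z_j$. Otherwise the two sides differ by $1$. In particular, on $Y_0:=Z_0$,
\begin{equation}\label{eqn.LC}
\rho_j(\nu)\ge\nu\bigl(K_{Y_0}+\Delta_m-\varphi_j^*(K_{Z_j}+\Sigma_j)\bigr)\qquad(j\ge m).
\end{equation}
For the moment define $P_m:=K_{Y_0}+\Delta_m-\varphi_m^*(K_{Z_m}+\Sigma_m)$, and keep the names of divisors under pushforward. Then $P_m$ is the canonical divisor of the foliation $\FF_m$ plus the horizontal part of $\Delta_m$. Its coefficient at a divisor $E$ above $D$ is $\rho_m(\ord_E)$.

\emph{The induction.} Suppose that $Y_0\dashrightarrow Y_{m-1}$ is a birational contraction over $\P^n\times Z_m$ with the following properties: $Y_{m-1}$ is $\Q$-factorial and klt, $(Y_{m-1},\Delta_m)$ is log canonical, \eqref{eqn.LC} holds on $Y_{m-1}$, and (1) and (2) hold for the indices below $m$. Let $L$ be the sum of positive Cartier multiples of $L_0:=H,L_1,\dots,L_{m-1}$.

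The boundary $\Delta_m-\varepsilon(D+\varphi_m^*\Sigma_m)$ is klt, and it is $\Q$-linearly equivalent to $\Delta_m$ over $\P^n\times Z_m$. Theorem~\ref{thm.MMP} therefore gives a sequence of $(K+\Delta_m)$-negative and $L$-trivial steps $Y_{m-1}\dashrightarrow Y_m$ after which
\[
L_m:=P_m+(2n+1)L
\]
is nef over $\P^n\times Z_m$. These steps are trivial for each of $L_0,\dots,L_{m-1}$, so (1) and (2) persist for the indices below $m$. They do not increase $\nu(K+\Delta_m)$, so log canonicity and \eqref{eqn.LC} persist. Both remain true when $\Delta_m$ is decreased to $\Delta_{m+1}$.

The case $j=m$ of \eqref{eqn.LC} is (1). It says precisely that $\FF_m$, together with the horizontal part of $\Delta_m$, is a log canonical foliated pair. Suppose that $L_m$ is negative on an extremal ray of the cone of curves of $Y_m$. By Theorem~\ref{thm.Cone} the ray is spanned by a curve $C$ in a fiber of $\varphi_m$ with $P_m\cdot C\ge-2n$. Then $L\cdot C=0$, so $C$ is contracted in $\P^n\times Z_m$. This contradicts relative nefness, and so $L_m$ is nef.

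\emph{The ample model.} For rational $c_j\ge0$ the divisor $L_n+\sum_{j<n}c_jL_j$ on $Y_n$ is semiample over $\P^n$ by the base point free theorem. All choices with positive $c_j$ define the same contraction $Y_n\to Y$. Hence every $L_j$, and so every $P_j$, descends to a $\Q$-Cartier divisor on $Y$. We replace $L_n$ by such a divisor with $c_0$ large, which is ample on $Y$. Write $L_n=a_0H+\sum a_jP_j$.

Above $\P^n\setminus D_0$ each divisor $P_j-\operatorname{div}(x_1\cdots x_j)$ is effective and exceptional, because the forms $\dlog x_i$ are logarithmic everywhere and regular on $U$. A non-negative combination of these divisors is relatively ample. By the negativity lemma it is zero, so $Y\to\P^n$ is an isomorphism there. In particular $P_m$ is given on $Y$ by the stated formula.

Finally, by (1), the space $H^0(Y,lL_n)$ consists of those $s\in A$ for which
\[
\nu(s)+l\Bigl(a_0\nu(H)+\sum a_j\rho_j(\nu)\Bigr)\ge0
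\]
for all divisorial $\nu$. This condition is Galois invariant, so $Y$ descends to $\E$.
\end{proof}

\subsection{The Singularities of the Flag Model}

Put $R_m:=P_m-P_{m-1}$, with $P_0=0$, and let $y\in Y$ be a closed point. The $R_m$ generate a finite subgroup of the local class group at $y$. Let $Y^\sharp$ be the associated normal cover of a neighborhood of $y$. It is \'etale in codimension one, has an abelian Galois group $G$, and has a single point above $y$, with local ring $(\OO,\mm)$. On $Y^\sharp$ we have $R_m=\operatorname{div}r_m$ for rational $G$-eigenfunctions $r_m$ whose characters generate the dual of $G$.

A derivation of $\OO$ is \emph{logarithmic} if it preserves the ideals of the components of $B$. Then $\xi h/h\in\OO$ whenever $\operatorname{div}h$ is supported on $B$.

\begin{lem}[Logarithmic Frames]\label{lem.Frames}
There are logarithmic derivations $\xi_m\in\FF_m$ with $\xi_mx_m=r_m$, and functions $h_m\in\OO^*\cup\{r_m\}$, such that $\det(\xi_ih_j/h_j)_{i,j\le m}$ is a unit for every $m$.
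\end{lem}
\begin{proof}
We use induction on $m$. Let $\eta_1,\dots,\eta_{m-1}$ be the $\OO$-combinations of $\xi_1,\dots,\xi_{m-1}$ dual to the $\dlog h_i$. Let $\xi\in\FF_m$ be the derivation with $\xi x_m=r_m$ that kills $h_1,\dots,h_{m-1}$. At each point of codimension one there is a logarithmic $\xi'\in\FF_m$ with $\xi'x_m=r_m$, by the definition of the radii. Since $\xi=\xi'-\sum(\xi'h_i/h_i)\eta_i$ and $\OO$ is normal, $\xi$ is logarithmic. Evaluation on $x_m$ and the $h_j$ gives
\begin{equation}\label{eqn.Bracket}
[\eta_i,\xi]=(\eta_ir_m/r_m)\,\xi .
\end{equation}
It suffices to show that $\xi(\OO)$ and $\xi r_m/r_m$ generate the unit ideal. Suppose that they do not. By \eqref{eqn.Bracket} the ideal they generate is stable under the $\eta_i$, and hence so is any of its minimal primes $\pp$. We localize at $\pp$ and first prove that
\begin{equation}\label{eqn.Nilp}
\xi^N(\pp)\subseteq\pp^2\quad\text{for some }N .
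\end{equation}

Lemma~\ref{lem.Rees}, applied to $\OO_\pp[\pp t,t^{-1}]$, gives a divisorial valuation $\nu$ centered at $\pp$ with $\nu(\xi)\ge0$. By the choice of $\pp$ we have $\wt\xi\,\wt r_m=0$. Put $F:=K_m(h_1,\dots,h_{m-1})$. On $F[x_m]$ we have $\xi=r_m\,d/dx_m$, so every element of $\gr_\nu F[x_m]$ is killed by a power of $\wt\xi$. All initial forms are algebraic over this ring. Hence either $\wt\xi=0$, or there is an element $\zeta$ with $\wt\xi\zeta=1$ such that all initial forms are algebraic over $(\ker\wt\xi)(\zeta)$. Exponentials are not algebraic functions, so $\wt\xi$ has no nonzero eigenvalue, even after an algebraic extension of its constants.

The graded pieces of $\gr_\nu\OO_\pp$ have finite dimension over the residue field, and $\wt\xi$ acts linearly on them. It is therefore nilpotent on each piece. So $\nu(\xi^N\pp)$ tends to infinity with $N$, and \eqref{eqn.Nilp} follows from the last statement of Lemma~\ref{lem.Rees}.

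Now consider the finitely generated algebra
\[
\RR:=\OO_\pp\bigl[\,t^{-1},\ \xi^j(\pp)\,t^{N+j}\ \ (0\le j<N)\,\bigr].
\]
It is stable under $t\xi$, by \eqref{eqn.Nilp} and because $\xi(\OO_\pp)\subseteq\pp$. It is stable under the $\eta_i$ by \eqref{eqn.Bracket}. Lemma~\ref{lem.Rees} gives a divisorial valuation $\nu'$ with $\nu'(\xi)>0$ and $\nu'(\xi_i)\ge0$ for $i<m$. The identity \eqref{eqn.Jac} for these derivations shows that $\rho_m(\nu')<\nu'(r_1\cdots r_m)=\nu'(P_m)$. This contradicts Theorem~\ref{thm.Model}(1).
\end{proof}

Thus the $\xi_m$ form a basis of the logarithmic derivations, and the $\dlog h_m$ form a basis of the dual module $\Omega$.

\begin{lem}[Toric Charts]\label{lem.Charts}
Let $g_1,\dots,g_s\in\mm$ be $G$-eigenfunctions whose differentials form a basis of the image of $d\mm$ in $\Omega/\mm\Omega$. Then
\[
\widehat\OO=k[[Q]][[g_1,\dots,g_s]]
\]
for a saturated affine monoid $Q$ without units. The divisor $B$ is the toric boundary of the first factor, and $G$ acts on each monomial by a character.
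\end{lem}
\begin{proof}
Complete the $dg_i$ to a basis of $\Omega$ by forms $\dlog t_j$, where $t_j\in\OO$ are eigenfunctions with zeros only on $B$. The dual basis consists of commuting derivations $\partial/\partial g_i$ and $\eta_j$. By Zariski's lemma, $\widehat\OO=\OO'[[g_1,\dots,g_s]]$, where $\OO'$ is the common kernel of the $\partial/\partial g_i$.

The $\eta_j$ commute with $G$ and preserve $\mm$. The nilpotent part of the Jordan decomposition of $\eta_j$ is a derivation that kills the transcendence basis formed by all the $g_i$ and $t_i$. So it vanishes, and $\OO'$ is topologically spanned by joint eigenvectors. The quotient of two of these with the same eigenvalues is killed by $n$ independent derivations and is therefore constant. Hence $\OO'$ is the completed algebra of the monoid $Q$ of eigenvalues, and $G$ preserves each eigenline. The monoid is saturated because $\widehat\OO$ is normal. The prime divisors stable under all logarithmic derivations are the components of $B$ on the one hand, and the toric divisors on the other.
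\end{proof}

Each $r_m$ is a monomial times a unit. Its exponent will be called the \emph{weight} of $r_m$. These weights span $Q^{\rm gp}\otimes\Q$, since otherwise a nonzero constant combination of the $\eta_j$ would kill all $\dlog h_m$ modulo $\mm$.

The cone $\sigma$ dual to $Q$ parametrizes monomial valuations. For these the $\xi_m$ form a basis of $\Theta_\nu$, so $e_m(\nu)=\nu(r_m)$. Hence \emph{the radii embed $\sigma$ linearly into $\R^n$}. In particular, different formal branches of $B$ at $y$ have different radii and belong to different components. The strata of $B$ are therefore normal and irreducible, and the cone $\sigma=\sigma_S$ depends only on the stratum $S$ through $y$.

\subsection{Coordinates along a Stratum}

Fix a stratum $S$ and an integer-valued $\nu$ in the interior of $\sigma_S$. The rings $\gr_\nu\OO_{Y,y}[1/B]$ for $y\in S$ define a variety $T$, affine over $S$, with function field $\wt K$. Locally
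\[
T=\bigl(S^\sharp\times\spec k[Q^{\rm gp}]\bigr)/G,
\]
where $S^\sharp\subset Y^\sharp$ is smooth. The action of $G$ is free, because it is faithful on the $r_m$. Let $C_m$ be the algebraic closure of $\wt K_m$ in $\wt K$. It is the common kernel of $\wt\xi_1,\dots,\wt\xi_m$ in $\wt K$.

\begin{lem}[Triangular Coordinates]\label{lem.Coord}
There is an \'etale morphism $\psi=(w_1,\dots,w_n)\colon T\to\A^n$ such that $w_m$ is homogeneous of the same weight as $r_m$, and
\[
w_m\in C_{m-1},\qquad \wt K_{m-1}\subseteq C_m(w_m).
\]
\end{lem}
\begin{proof}
Let $\widehat K$ be the completion of $K$ at $\nu$ and $\mathcal A_y\subseteq\widehat K$ the closure of $\OO_{Y,y}[1/B]$. In this proof derivations have coefficients in $\widehat K$. By descending induction we construct $X_m\in\bigcap_{y\in S}\mathcal A_y$ such that $\nu(X_m)=e_m$ and $\FF_m$ kills $x_m-X_m$.

Call a derivation $\Lambda$ an \emph{Euler derivation} if $\nu(\Lambda a-\nu(a)a)>\nu(a)$ for all $a\neq0$. Every element is then uniquely a convergent sum of eigenvectors of $\Lambda$, and the value of an eigenvector equals its eigenvalue. The same holds for the action of $\operatorname{ad}\Lambda$ on derivations.

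Fix $y$. The $G$-invariant derivation $\sum\nu(t_j)\eta_j$ is an Euler derivation. The matrix $(\xi_iX_j/r_j)_{i,j>m}$ is unipotent triangular with entries of non-negative value. So we can add a combination of the $\xi_i$, with coefficients of positive value, to achieve $\Lambda X_j=e_jX_j$ for $j>m$. After averaging over $G$, we have an Euler derivation $\Lambda$ with this property that preserves $\mathcal A_y$.

The space $\FF_m$ is the annihilator of $X_{m+1},\dots,X_n$, so it is stable under $\operatorname{ad}\Lambda$. It therefore has a basis of derivations of value zero that commute with $\Lambda$. These send $x_m$ to elements of value at least $e_m$. Consequently they kill each $\Lambda$-component of $x_m$ with eigenvalue below $e_m$. Let $X_m\in\mathcal A_y$ be the sum of the other components. Its value is exactly $e_m$, because $\xi_mX_m=r_m$.

Let $\Lambda'$ be the derivation obtained at another point of $S$. Then $\Lambda-\Lambda'\in\FF_m$, so the discarded components are also eigenvectors of $\Lambda'$. Hence $X_m$ does not depend on $y$, which completes the induction.

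The initial form $\wt X_m$ is regular on $T$, with $\wt\xi_i\wt X_m=0$ for $i<m$ and $\wt\xi_m\wt X_m=\wt r_m$. The $\wt\xi_i$ preserve weights, so the component $w_m$ of $\wt X_m$ with the weight of $r_m$ satisfies the same equations. The $\wt\xi_i$ frame the tangent bundle of $S^\sharp\times\spec k[Q^{\rm gp}]$, so $\psi$ is \'etale.

Finally, write an element of $K_m[x_m]$ as $\sum b_iX_m^i$ with coefficients killed by $\FF_m$. Then $\wt b_i\in C_m$, while $\wt X_m\in w_m+C_m$ is transcendental over $C_m$. So no initial terms cancel, and the initial form lies in $C_m[w_m]$.
\end{proof}

\begin{cor}[Purity]\label{cor.Pure}
Every cone $\sigma_S$ is a face of the $n$-dimensional cone of a zero-dimensional stratum.
\end{cor}
\begin{proof}
We must show that a closed stratum $S$ is a point. It maps into a torus orbit of $\P^n$, hence to a point. Suppose that $R_1,\dots,R_{m-1}$ are numerically trivial on $S$. Then $R_m$ is nef on $S$ by Theorem~\ref{thm.Model}(2). But a power of $w_m$ is a nonzero section of a negative multiple of $R_m|_S$. So $w_m$ has no zeros and $R_m$ is numerically trivial. By induction this holds for all $m$.

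A Laurent monomial of weight zero in the $w_m$ is now a regular function on $S$, hence constant. Since the $w_m$ are algebraically independent, their weights are linearly independent. Thus $Q$ has rank $n$.
\end{proof}

The functions $z_j:=w_j/\wt r_j$ are regular on $S^\sharp$. A \emph{cell} of $S$ is a connected component of the locus where the set $I:=\{j\mid z_j=0\}$ is constant. We also count $U$ as a cell.

\begin{cor}[Structure along Cells]\label{cor.Cells}
At a point $y\in S$, the variety $Y$ is formally the product of the cell through $y$ and a toric variety with cone $\sigma_S\times\R_{\ge0}^I$. The $r_j$ with $j\notin I$ are $G$-invariant, and their weights span $Q^{\rm gp}\otimes\Q$.
\end{cor}
\begin{proof}
The character of $z_j$ is inverse to that of $r_j$. It is trivial if $z_j$ is a unit. As $\psi$ is \'etale, the $z_j$ with $j\in I$ are part of a coordinate system of $S^\sharp$. We include lifts of them among the $g_i$ of Lemma~\ref{lem.Charts}. By Lemma~\ref{lem.Frames} the characters of $G$ on $\Omega/\mm\Omega$ are those of $z_1,\dots,z_n$. So the remaining $g_i$ are invariant, which gives the product structure. If the weights in question did not span, $\psi$ would contract the orbit of a one-parameter subgroup above $y$.
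\end{proof}

\section{Counting Formal Prime Divisors}\label{sec.Count}

We have no control over the tower from which $Y$ was obtained. The bounds will instead come from a property of its monomial valuations.

\subsection{Rigid Valuations}

Let $\nu$ have \emph{maximal rank}, that is, value group $\Gamma\cong\Z^n$. For $\xi\in\Theta_\nu$ the residue of $\xi h/h$ is an additive function of $\nu(h)$, the \emph{symbol} of $\xi$. The symbols of a basis of $\Theta_\nu$ form a basis of $\operatorname{Hom}(\Gamma,k)$. Comparing dimensions, the symbols of $\FF_m\cap\Theta_\nu$ form the annihilator of $\Gamma_m:=\nu(K_m^*)\otimes\Q$.

Choose $h_m\in k[x_m,\dots,x_n]$ of minimal degree in $x_m$ with $\nu(h_m)\notin\Gamma_m$. For a triangular basis of $\Theta_\nu$ as in \eqref{eqn.Jac}, $\xi_mh_m/h_m$ is a unit. Therefore
\[
e_m=\nu(h_m)-\nu(\partial_mh_m)\in\nu(h_m)+\Gamma_m .
\]
It follows that $e_{m+1},\dots,e_n$ is a basis of $\Gamma_m$. Let $\theta_1,\dots,\theta_n$ be the basis dual to $e_1,\dots,e_n$, and abbreviate $\theta_m(s):=\theta_m(\nu(s))$. Then $\theta_m(h_m)=1$, and $\theta_1,\dots,\theta_m$ span the symbols of $\FF_m\cap\Theta_\nu$.

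\begin{dfn}[Rigid Valuations]
A valuation of maximal rank is \emph{rigid} if each $\theta_m$ is negative on some element of $A$.
\end{dfn}

\begin{lem}[Rigidity of the Flag Model]\label{lem.Rigid}
Every valuation of maximal rank in a cone $\sigma_S$ is rigid.
\end{lem}
\begin{proof}
The number $\nu(H)$ is the value of one of the units $1,x_1^{-1},\dots,x_n^{-1}$ of $A$. So we may assume that $\theta_m(\nu(H))=0$. For rational $\varepsilon>0$ and suitable $l$, the ample divisor $l(L_m+\varepsilon L_n)$ has a section $s\in A$ that does not vanish at $S$. Since $\nu(P_j)=e_1+\dots+e_j$, we get $\theta_m(s)=-l(1+O(\varepsilon))$.
\end{proof}

Let $W_\delta:=\{a/f^\delta\mid a\in k[x],\ \deg a\le\delta(\deg f+1)\}$. These spaces form a multiplicative filtration of $A$, and $W:=W_{2^n}$ has small dimension. The next result is the source of all our bounds.

\begin{thm}[Rigidity in Low Degree]\label{thm.Frob}
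If $\nu$ is rigid, there is an $s\in W$ with $\theta_m(s)<0$ for all $m$.
\end{thm}
\begin{proof}
\emph{Reduction modulo $p$.} Put $J_m:=J_m(h_1,\dots,h_m)$, so that $\nu(J_m)=-\rho_m$. Choose a basis of $W$ with distinct values, and elements of $A$ on which the $\theta_m$ are negative. The valuation $\nu$ is monomial at a point of a smooth model. Spread out this model and reduce modulo a general maximal ideal of the coefficient ring.

We obtain a valuation of $\overline{\mathbb F}_p(x_1,\dots,x_n)$ with the same group $\Gamma$, for which the $h_m$, the $J_m$ and the chosen elements keep their values. We may assume that $f$ keeps its degree and that the $\nu(h_j)$ generate a subgroup of index prime to $p$. The set of values on $W$ is unchanged. So we may work in characteristic $p$, keeping the vectors $e_j$ and $\rho_m$.

\emph{Traces.} Let $q$ be a power of $p$. Expand $s\in K$ over the field $K^qK_m$ in the monomials in $x_1,\dots,x_m$ with exponents in $[0,q)$. Let $\Tr_m(s)$ be the coefficient of $(x_1\cdots x_m)^{q-1}$. This operator is $K^q$-linear and does not raise the degree of polynomials. Hence
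\begin{equation}\label{eqn.TrDeg}
\Tr_m(W_{q\delta})\subseteq W_{q\delta},\qquad \Tr_n(W_{q\delta})\subseteq\{s^q\mid s\in W_\delta\}.
\end{equation}
The iterated relative Cartier operator is independent of coordinates \cite[Thm.~7.2]{Katz}. This means that $\Tr_m(s)=J_m^q\,b_0$, where $b_0$ is the constant term in the corresponding expansion of $s/J_m$ in $h_1,\dots,h_m$.

The monomials in $h_1,\dots,h_n$ with exponents in $[0,q)$ have distinct values modulo $q\Gamma$ and form a basis of $K$ over $K^q$. Those involving only $h_{m+1},\dots,h_n$ span $K^qK_m$. So $b_0$ contains the initial term of $s/J_m$ whenever $\nu(s/J_m)\in q\Gamma+(\Gamma\cap\Gamma_m)$. In other words,
\begin{equation}\label{eqn.TrVal}
\nu(s)+\rho_m\in q\Gamma+(\Gamma\cap\Gamma_m)\quad\Longrightarrow\quad\nu(\Tr_ms)=\nu(s)-(q-1)\rho_m .
\end{equation}

\emph{The convex set.} Let $\KK\subseteq\Gamma\otimes\R$ be the closed convex hull of the points $\nu(s)/\delta$ with $0\ne s\in W_\delta$. It contains $0$ and has interior points. By Theorem~\ref{thm.KK}, if $\gamma_q\in\Gamma$ and $\gamma_q/q$ converges to an interior point of $\delta\KK$, then $\gamma_q$ is a value on $W_{q\delta}$ for large $q$. We claim that there are points
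\[
u_m\in 2^{m-1}\KK\cap\Bigl(-e_m-\sum_{j<m}\R_{\ge0}\,e_j\Bigr)\qquad(1\le m\le n).
\]

Suppose that $u_1,\dots,u_{m-1}$ are given. By rigidity $\theta_m$ takes both signs on $\KK$. So there are interior points $z$ of $\KK$, arbitrarily close to $0$, with $\theta_m(z)=0$. Choose $t_{m-1},\dots,t_1\in[0,1]$ in this order so that the first $m-1$ coordinates of
\[
u:=z+\sum_{j<m}t_ju_j
\]
are integers. Then $\theta_m(u)=0$, and $u$ is interior to $2^{m-1}\KK$. For large $q$ the vector
\[
\gamma_q:=-\rho_m+\sum_{j=1}^n\lfloor q\,\theta_j(u)\rfloor e_j
\]
is the value of an element of $W_{2^{m-1}q}$, and this element satisfies the hypothesis of \eqref{eqn.TrVal}. Apply $\Tr_m$ and let $q\to\infty$. By \eqref{eqn.TrDeg} we get $u-\rho_m\in2^{m-1}\KK$. Now let $z\to0$ along a sequence for which the $t_j$ converge. The limit $\sum t_ju_j-\rho_m$ is the required point $u_m$.

Finally take any interior point $z$ close to $0$, and choose $t_j\in[0,1]$ so that all coordinates of $u:=z+\sum_{j\le n}t_ju_j$ are integers. They are less than $1$, hence at most $0$, and $u$ is interior to $2^n\KK$. For large $q$ some element of $W_{2^nq}$ has value $qu-\rho_n$. Its image under $\Tr_n$ is the $q$-th power of an element of $W$ of value $u-\rho_n$. All coordinates of this vector are negative.
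\end{proof}

\subsection{A Common Supply of Adapted Functions}

The element in Theorem~\ref{thm.Frob} depends on $\nu$. Wronskians remove this dependence.

\begin{lem}[Adapted Functions of Small Degree]\label{lem.Supply}
There is a set $\GG$, of small cardinality, of $n$-tuples of rational functions of small degree with the following property. For every valuation $\nu$ in a cone $\sigma_S$ there is a $g\in\GG$ such that $(g_1,\dots,g_m)$ is adapted to $\nu$ for all $m$.
\end{lem}
\begin{proof}
We build the tuples one entry at a time. Suppose that $g_1,\dots,g_{m-1}$ are given, with $J_i:=J_i(g_1,\dots,g_i)\neq0$ for $i<m$. Let $\nabla\in\FF_m$ be the derivation that kills them and has $\nabla x_m=1$. From a basis of $W$ select a maximal subset $s_1,\dots,s_l$ that is linearly independent over $\ker\nabla$. Let $V_j\ne0$ be the Wronskian of $s_1,\dots,s_j$ with respect to $\nabla$, and put $V_0:=1$. As $g_m$ we allow each of
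\[
J_1,\dots,J_{m-1},\ V_1,\dots,V_l
\]
for which $J_m\ne0$. In each step the number of tuples is multiplied by at most $n+\dim W$. The degrees are multiplied by a polynomial in $d$, $n$ and $\dim W$, because the degree of $\nabla^is$ grows only linearly in $i$. After $n$ steps both are still small.

Let $\nu$ be rigid, and suppose that $(g_1,\dots,g_i)$ is adapted for all $i<m$. If $\nu(r)=e_m$, then $r\nabla$ belongs to $\Theta_\nu$. Its symbol $\vartheta$ is a nonzero combination of $\theta_1,\dots,\theta_m$ that kills the values of $g_1,\dots,g_{m-1}$. We need a candidate $g_m$ whose value is not killed by $\vartheta$.

Suppose that there is none. Since $\nu(J_i)=-\rho_i$, the symbol $\vartheta$ is a multiple of $\theta_m$. Moreover, the functions $b_j:=\nabla V_j/V_j-\nabla V_{j-1}/V_{j-1}$ have $\nu(b_j)>-e_m$. Hence for every $h$ with $\theta_m(h)<0$,
\[
\nu\bigl((\nabla-b_j)h\bigr)=\nu(h)-e_m,
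\]
and $\theta_m$ is again negative on this value. So the operator $(\nabla-b_l)\cdots(\nabla-b_1)$ kills no such $h$. But this product is the classical factorization of the monic operator with solutions $s_1,\dots,s_l$, and so it kills $W$. This contradicts Theorem~\ref{thm.Frob}.

By Corollary~\ref{cor.Pure} and Lemma~\ref{lem.Rigid}, an arbitrary $\nu\in\sigma_S$ is a limit of rigid valuations in an $n$-dimensional cone. Both sides of the equations $\nu(J_m)=-\rho_m(\nu)$ are continuous on that cone. Since $\GG$ is finite, the lemma follows.
\end{proof}

\subsection{Strata and Cells}

\begin{lem}[Bounding the Components]\label{lem.Rays}
The number of components $E$ of $B$ is small. So are the numbers $e_j(\ord_E)$, $\ord_E(H)$ and $\ord_E(D)$.
\end{lem}
\begin{proof}
Choose $g\in\GG$ for $\ord_E$. The restriction of $\ord_E$ to $k(g)$ is the monomial valuation with weight vector $a:=(\ord_Eg_i)_i$. We shall prove that $a$ is small. This suffices: by Lemma~\ref{lem.Bezout} each such valuation has a small number of extensions to $K$, and these take small values on $x_i$, $f$ and $J_m(g_1,\dots,g_m)$.

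Let $\mathcal M$ consist of $1,x_1,\dots,x_n,f$ and the nonzero $J_m(g')$ for all subtuples $g'$ of $g$. Take the irreducible equations over $k[g]$ of the members of $\mathcal M$, of their nonzero pairwise sums, and of a linear form that is a primitive element of $K/k(g)$. Let $\Phi\in k[g]$ be the product of their leading and constant coefficients and the discriminant of the last equation. It has small degree. The integral closure of $k[g^{\pm1},1/\Phi]$ in $K$ is finite \'etale and contains $A$. The members of $\mathcal M$ and their nonzero pairwise sums are units in it.

We claim that the face of the Newton polytope of $\Phi$ on which $a$ is minimal has dimension $n-1$. The primitive vector in the direction of $a$ is then small by Cramer's rule. Also $\gcd(a)\le[K:k(g)]$, so $a$ is small.

Suppose instead that a primitive integer vector $b\notin\Q a$ is constant on this face. Write $k(g)=F(t)$, where $F$ is generated by the monomials of $b$-degree $0$ and $t$ is a monomial of $b$-degree $1$. The residue field of $F$ has transcendence degree $n-2$. As a Laurent polynomial in $t$ over $F$, the function $\Phi$ has a single term of least value. So it has no zeros on a thin annulus around the circle $\nu(t)=\ord_E(t)$, taken over the completed algebraic closure of $F$.

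By Theorem~\ref{thm.Annuli} the preimage of this annulus in our \'etale cover is a disjoint union of annuli. The valuation $\ord_E$ extends to a point on the skeleton of one of them. Moving along this skeleton gives valuations $\nu_\varepsilon$ of $K$ that are monomial on $k(g)$ with weights $a+\varepsilon b$. In particular $g$ is adapted to all of them.

The function $\varepsilon\mapsto\nu_\varepsilon(h)$ is concave for $h\in A$ and affine for $h\in\mathcal M$. Two members of $\mathcal M$ with the same value at $\varepsilon=0$ have the same slope, since otherwise their sum would not be a unit. Now $-\nu_\varepsilon(H)$ and $-\rho_j(\nu_\varepsilon)$ are minima of values of members of $\mathcal M$. Write $L_n=a_0H+\sum a_jP_j$ and let $l$ be sufficiently divisible. We obtain a product $u$ of members of $\mathcal M$ such that, for rational $\varepsilon$ near $0$,
\[
\nu_\varepsilon(u)=-l\Bigl(a_0\nu_\varepsilon(H)+\sum a_j\rho_j(\nu_\varepsilon)\Bigr)\le-\nu_\varepsilon(lL_n).
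\]
The inequality is Theorem~\ref{thm.Model}(1), and it is an equality at $\varepsilon=0$.

Let $s$ be a section of $lL_n$ that does not vanish along $E$. The concave function $\nu_\varepsilon(s/u)$ is non-negative near $0$ and vanishes at $0$. So it vanishes near $0$, and the Laurent series of $s/u$ is dominated there by its constant term. The residue of $s/u$ is therefore algebraic over the residue field of $F$. But $L_n$ is ample, so the ratios of such sections generate $k(E)$, which has transcendence degree $n-1$. This contradiction proves the claim.
\end{proof}

\begin{lem}[Bounding the Cells]\label{lem.CountCells}
The number of cells of $Y$ is small. In the charts of Corollary~\ref{cor.Cells}, every simplicial cone spanned by rays of $\sigma_S\times\R^I_{\ge0}$ has small multiplicity.
\end{lem}
\begin{proof}
For a stratum $S$ let $\nu\in\sigma_S$ be the sum of the $\ord_E$ with $E\supseteq S$. Its log discrepancy over $\P^n$ is $\rho_n(\nu)+(n+1)\nu(H)$, which is small by Lemma~\ref{lem.Rays}. A hypersurface of degree $\delta$ has log canonical threshold at least $1/\delta$, so $\nu$ takes small values on all functions of small degree. Choose $g\in\GG$ for $\nu$. Then $\nu$ extends a monomial valuation of $k(g)$ with small integer weights. Since $\nu$ determines $S$, the number of strata is small.

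The preimage in $T$ of a cell of $S$ is a union of components of the $\psi$-preimage of one of the $2^n$ torus orbits of $\A^n$. As $\psi$ is \'etale, $S$ has at most $2^n\deg\psi$ cells. The elements $\wt g_1,\dots,\wt g_{m-1}$ are algebraically independent over $C_{m-1}$. With Lemma~\ref{lem.Coord} this gives
\begin{align*}
[C_{m-1}:C_m(w_m)]&\le[C_{m-1}:\wt K_{m-1}]\le[\wt K:\wt K_{m-1}(\wt g_1,\dots,\wt g_{m-1})]\\
&\le[K:K_{m-1}(g_1,\dots,g_{m-1})].
\end{align*}
The last degree is small by Lemma~\ref{lem.Bezout}. Hence $\deg\psi\le\prod_m[C_{m-1}:C_m(w_m)]$ is small.

The group $G$ acts faithfully on $k[Q^{\rm gp}]$. By Corollary~\ref{cor.Cells} it fixes the monomials of a sublattice of full rank spanned by weights of some of the $r_j$. The index of this sublattice divides a nonzero minor of the matrix $(e_j(\ord_E))$, so $|G|$ is small. The $|G|$-th powers of the monomials of the $r_j$ and of the coordinates indexed by $I$ are characters of the chart of $Y$. They span a lattice of full rank and take small values on all primitive ray vectors. This bounds the multiplicities.
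\end{proof}

\subsection{Desingularization of Locally Toric Varieties}

The model $Y$ need not be toroidal, because the coordinates indexed by $I$ do not define global divisors. We therefore need subdivisions that do not depend on charts.

\begin{dfn}[Labeled Varieties]
A \emph{labeled variety} is a normal projective $\E$-scheme of dimension $n$ with reduced divisors $B_1,\dots,B_b$ and, over $k$, a finite partition into connected locally closed cells, subject to the following conditions. At each closed point it is formally the product of the cell, which is smooth, and an affine toric variety $U_\tau$ at its fixed point. The $B_i$ through the point correspond to distinct toric prime divisors, and these generate the class group of $U_\tau$.
\end{dfn}

\begin{lem}[Economical Toric Desingularization]\label{lem.Toric}
Suppose that a labeled variety has at most $N$ cells, that each cone $\tau$ has at most $N$ rays, and that the simplicial cones spanned by these rays have multiplicity at most $\mu$. Then it has a projective desingularization over $\E$ that is an isomorphism over the smooth locus, such that the preimage of $\bigcup B_i$ is a simple normal crossing divisor with at most $(2N\mu)^{O(n^2)}$ strata. This divisor is a union of smooth divisors defined over $\E$. Under pullback, the largest coefficient of an effective Cartier divisor supported on $\bigcup B_i$ grows by a factor of at most $\mu^{O(n^2)}$.
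\end{lem}
\begin{proof}
All blow ups below are normalized. First blow up $\OO(-lB_i)$ for each $i$ in turn, with $l$ sufficiently divisible. In each chart this is the star subdivision at the ray of $B_i$. Afterwards all $B_i$ are $\Q$-Cartier, so each fan is simplicial. It has at most $N^n$ maximal cones.

Suppose that some cone, with primitive generators $v_i$, is still singular. It contains a lattice point $v=\sum\lambda_iv_i$, with $0\le\lambda_i<1$, of prime order $p$ modulo $\sum\Z v_i$. For each $i$, fewer than $p/(2n)$ of the $p-1$ nonzero multiples of $v$ have an $i$-th coefficient with fractional part above $1-1/(2n)$. So we may assume that
\begin{equation}\label{eqn.Short}
\lambda_i\le1-\tfrac1{2n}\qquad\text{for all }i .
\end{equation}

The point $v$ defines a character of the local class group that sends the $i$-th toric divisor to $\lambda_i$. It thereby defines a homomorphism $\gamma\colon\bigoplus\Z B_j\to\Q/\Z$, whose values we represent in $[0,1)$. Consider the ideal sheaf
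\[
\mathfrak a_l:=\sum\OO(M_1)\cdots\OO(M_s),
\]
where the sum runs over all finite families $M_i\in\bigoplus\Z B_j$ with $\sum M_i=0$ and $\sum\gamma(M_i)\ge l$. It is defined over $\E$.

At a point where $\gamma$ does not factor through the local class group, $\mathfrak a_l$ is the unit ideal. At any other point $\gamma$ comes from a vector $v$ as above, and $\mathfrak a_l$ is generated by the monomials of $v$-value at least $l$. Indeed, the $v$-value of a monomial in $\OO(M)$, added to $v(M)$, is non-negative and congruent to $\gamma(M)$ modulo $1$. This gives one inclusion. For the other, note that the $i$-th toric divisor is cut out by a monomial section of some $\OO(M)$ with $\gamma(M)=\lambda_i$, and factor a given monomial into such sections.

The nonzero $\lambda_i$ are locally constant on the zero set of $\mathfrak a_l$. We keep only the connected components on which \eqref{eqn.Short} holds, which is a Galois invariant condition, and blow up $\mathfrak a_l$ there for sufficiently divisible $l$. In every chart this performs star subdivisions at vectors satisfying \eqref{eqn.Short}, with disjoint stars. We add the exceptional divisor to the list of the $B_i$. The list again generates all local class groups, so we can repeat the step.

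Each step replaces an affected maximal cone by at most $n$ cones, whose multiplicities are at most $1-1/(2n)$ times the old one. Any chain of successive subdivisions therefore has length at most $2n\ln\mu$. So each cone is split into at most $\mu^{2n\ln n}$ pieces. The values of a non-negative linear function on primitive generators grow by at most the same factor.

Choose one point in each cell. The image of a center, or of the closure of a stratum, is closed and is a union of orbit closures times the cell in every chart. It thus contains every cell that it meets, and so it is visible in the fan at one of the chosen points. This proves termination and the bound on the number of strata.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.Main}]
Group the components of $B$ according to their vectors of radii. The resulting divisors are defined over $\E$ and have at most one branch at each point. They generate the local class groups in the charts of Corollary~\ref{cor.Cells}, because the toric divisor indexed by $j\in I$ is linearly equivalent to $-R_j$. So $Y$ is a labeled variety.

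By Lemmas~\ref{lem.Rays}, \ref{lem.CountCells} and~\ref{lem.Toric} we obtain a smooth projective $Y'\to\P^n$, an isomorphism outside $D_0$, on which $D$ has simple normal crossing support, small multiplicities and a small number of strata.

Now we follow Jung. Let $X''$ be the normalization of $Y'$ in $\E(X)$. It maps to $X$, and it is smooth and isomorphic to $X$ above $\P^n\setminus D_0$. By Abhyankar's lemma it is locally toric, given by an orthant and a sublattice of index at most $d$. Its multiplicities are therefore at most $d^n$. Label it by the reduced preimages of the smooth divisors from Lemma~\ref{lem.Toric}, and take as cells the components of the preimages of $U$ and of the strata. Passing to $X''$ multiplies the number of these sets, and the coefficients of $D$, by at most $d$. A second application of Lemma~\ref{lem.Toric} gives $X'$.
\end{proof}

\section{Conclusion}\label{sec.Conclusion}

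We have shown that Jung's method yields, in every dimension, a formal desingularization above the discriminant whose size is singly exponential. By Example~\ref{ex.Lower} this is optimal up to the polynomial in the exponent. We have not tried to minimize that polynomial, and we do not know whether it can be taken linear.

Our result bounds the size of the desingularization. It does not bound the degree of a projective embedding of $X'$, and it does not give an algorithm with singly exponential running time. A natural first step towards both would be to bound the coefficients of the nef divisors $L_m$. We also do not prove that the same size can be achieved by a desingularization that is an isomorphism over the whole smooth locus of $X$.

\appendix
\section{Some Local Algebra and Birational Geometry}

\begin{lem}[Derivations at a Valuation]\label{lem.Lattice}
Let $\nu$ be a valuation of a function field of dimension $n$ over $k$. Then $\Theta_\nu$ is free of rank $n$, and a basis of it induces a basis of the derivations of $\wt K$. The derivations $g_i\,\partial/\partial g_i$ form a basis of $\Theta_\nu$ if and only if $\wt g_1,\dots,\wt g_n$ are algebraically independent.
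\end{lem}
\begin{proof}
The valuation is monomial in regular parameters at a point of a smooth model \cite{ELS}. Add units whose residues form a transcendence basis of the residue field of that point, to obtain $u_1,\dots,u_n$. The derivations $u_i\,\partial/\partial u_i$ lie in $\Theta_\nu$ and are dual to the $\dlog u_i$, so they form a basis. The rest is the Jacobian criterion in $\wt K$.
\end{proof}

\begin{lem}[Invariant Rees Valuations]\label{lem.Rees}
Let $(O,\pp)$ be a normal local domain of positive dimension, essentially of finite type over $k$. Let $\RR\subseteq O[t,t^{-1}]$ be a finitely generated graded algebra containing $O[\pp t,t^{-1}]$, whose coefficients in positive degrees lie in $\pp$. Then there is a divisorial valuation $\nu$ centered at $\pp$ such that $\nu(\xi)\ge0$ whenever $\xi$ preserves $\RR$, and $\nu(\xi)>0$ whenever $t\xi$ does. Elements of $O$ of sufficiently large value lie in $\pp^2$.
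\end{lem}
\begin{proof}
Take the valuation at a minimal prime of $t^{-1}$ in the normalization of $\RR$, and restrict it to the fraction field of $O$. In characteristic zero, derivations extend to the normalization \cite{Sei} and preserve the minimal primes of invariant ideals. So a derivation of $\RR$ that kills $t$ has non-negative value. The last statement follows from Izumi's theorem \cite{Rees}.
\end{proof}

\begin{lem}[B\'ezout Bounds]\label{lem.Bezout}
Let $g_1,\dots,g_n,h\in k(x_1,\dots,x_n)$ have degree at most $\delta$, with the $g_i$ algebraically independent. Then $[k(x):k(g)]$ and the degree of the irreducible relation between $g_1,\dots,g_n,h$ are at most $((n+1)\delta)^n$.
\end{lem}
\begin{proof}
Pass to a common denominator and apply B\'ezout's inequality.
\end{proof}

\begin{thm}[Weak Toroidalization, {\cite[Thm.~2.1]{AK}}]\label{thm.AK}
A surjective morphism of projective $k$-varieties with geometrically integral generic fiber becomes, after projective birational modifications of source and target, a toroidal (hence log smooth) morphism of smooth varieties with simple normal crossing boundaries. The boundary of the source can be required to contain the preimage of a given proper closed subset.
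\end{thm}

\begin{thm}[Relative Minimal Models]\label{thm.MMP}
Let $(V,\Delta)$ be a projective $\Q$-factorial klt pair of dimension $n$, let $V\to Z$ be birational onto its image, and let $L$ be a nef Cartier divisor. There is a finite sequence of $(K_V+\Delta)$-negative, $L$-trivial divisorial contractions and flips over $Z$ after which $K_V+\Delta+(2n+1)L$ is nef over $Z$. A nef Cartier divisor that is trivial on the contracted rays remains nef and Cartier, with the same pullback to a common resolution.
\end{thm}
\begin{proof}
Over $Z$ the divisor $L$ is nef and big, so $(2n+1)L$ can be absorbed in a klt boundary. The minimal model program with scaling then terminates \cite{BCHM}. Each contracted ray contains a curve $C$ with $(K_V+\Delta)\cdot C\ge-2n$ \cite{Kaw}, which forces $L\cdot C=0$. The last statement is part of the contraction theorem \cite[Thm.~3.25]{KM}.
\end{proof}

\begin{thm}[Cone Theorem for Foliations, {\cite[Thm.~3.9]{ACSS}}]\label{thm.Cone}
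Let $\FF$ be the foliation induced by a contraction $V\to Z$ of normal projective varieties, and let $\Delta\ge0$. Assume that $(\FF,\Delta)$ is log canonical: $K_\FF+\Delta$ is $\Q$-Cartier, and its discrepancy is at least $-1$ at horizontal divisors and at least $0$ at vertical ones. Then every $(K_\FF+\Delta)$-negative extremal ray is spanned by a rational curve $C$ in a fiber with $(K_\FF+\Delta)\cdot C\ge-2\dim V$.
\end{thm}

\begin{thm}[Semigroups and Their Cones, {\cite[Thm.~1.6]{KK}}]\label{thm.KK}
Let $\Sigma$ be a subsemigroup of a lattice that generates it as a group. Let $C$ be a closed strictly convex cone which, apart from its apex, lies in the interior of the cone spanned by $\Sigma$. Then all but finitely many lattice points of $C$ belong to $\Sigma$.
\end{thm}

\begin{thm}[Coverings of Annuli, {\cite[\S6.3]{Berk}}]\label{thm.Annuli}
Over a complete algebraically closed non-archimedean field of residue characteristic zero, every connected finite \'etale covering of an open annulus is obtained by extracting a root of the coordinate.
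\end{thm}

\end{document}
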